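\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\La}{\operatorname{La}}
\newcommand{\lu}{\operatorname{lu}}
\newcommand{\hgt}{\operatorname{ht}}

\title{The Number of $P$-free Families in the Boolean Lattice and its Generalizations}
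\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every finite poset $P$ there is a constant $\pi(P)$ such that, as $n\to\infty$ and uniformly in $t\ge2$, the largest subset of $[t]^n$ with no copy of $P$ has size $(\pi(P)+o(1))N(t,n)$, and the number of subsets with no copy of $P$ is
\[\exp_2\bigl((\pi(P)+o(1))N(t,n)\bigr),\]
where $N(t,n)$ is the width of $[t]^n$. The case of a two-element chain is Dedekind's problem.

For $t=2$, this shows that the limit in the forbidden subposet problem always exists, as conjectured by Griggs and Lu. It also proves the counting conjecture of Gerbner, Nagy, Patk\'os and Vizer for non-induced copies.
\end{abstract}

\section{Introduction}

Dedekind's problem \cite{Ded} is to count the antichains of the Boolean lattice $B_n=\{0,1\}^n$. Write $\alpha(X)$ for the number of antichains of a poset $X$, and $\log$ for $\log_2$. Kleitman \cite{Kle} proved that
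\[\log\alpha(B_n)=(1+o(1))\binom{n}{\lfloor n/2\rfloor},\]
so on the logarithmic scale there are no more antichains than there are subsets of one largest antichain. Entropy proofs were later found by Pippenger \cite{Pip} and Kahn \cite{Kahn}.

Now let $[t]^n=\{0,\dots,t-1\}^n$, ordered coordinatewise, and let $N(t,n)$ be the size of its largest layer. It is known (see \cite{MR} and \cite[Section 2]{FRT}) that, as $n\to\infty$ and uniformly in $t\ge 2$,
\begin{equation}\label{eq:width}
N(t,n)=(1+o(1))\frac{t^n}{\sqrt{2\pi}\,\sigma},\qquad\text{where }\sigma^2=\frac{n(t^2-1)}{12}.
\end{equation}
Motivated by a Ramsey problem, Moshkovitz and Shapira \cite{MS} asked whether Kleitman's theorem extends to $[t]^n$ uniformly in $t$. Following work of Carroll, Cooper and Tetali \cite{CCT} and of Pohoata and Zakharov \cite{PZ}, this was shown for $t\ll n/\log^3n$ by Park, Sarantis and Tetali \cite{PST}, and then in general by Falgas-Ravry, R\"aty and Tomon.

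\begin{theorem}[\cite{FRT}]\label{thm:FRT}
There is a constant $c$ such that for all $t,n\ge2$,
\[\log\alpha([t]^n)\le\Bigl(1+\frac{c\log^3n}{n}\Bigr)N(t,n).\]
\end{theorem}

\noindent For $t=3$, Jenssen, Park and Sarantis \cite{JPS} have since found the asymptotics of $\alpha([t]^n)$ itself.

An antichain is a set with no two-element chain, and one may ask whether Kleitman's phenomenon persists when some other poset is forbidden. A \emph{copy} of a poset $P$ in $X$ is the image of an order-preserving injection $P\to X$ (so copies need not be induced). We say that $X$ \emph{contains} $P$ if it has a copy of $P$, and that it is \emph{$P$-free} otherwise. Let $\La(X,P)$ be the largest size of a $P$-free subset of $X$, and $\alpha(X,P)$ the number of $P$-free subsets. Trivially,
\begin{equation}\label{eq:triv}
\log\alpha(X,P)\ge\La(X,P).
\end{equation}
Gerbner, Nagy, Patk\'os and Vizer \cite{GNPV} conjectured that \eqref{eq:triv} is asymptotically tight for $X=B_n$. (One must exclude antichains $P$, for which $\La$ is bounded.) The conjecture has been confirmed for various posets whose extremal families are understood, most notably by Balogh, Garcia and Wigal.

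\begin{theorem}[\cite{BGW}]\label{thm:BGW}
If the Hasse diagram of $P$ is a tree and its longest chain has $h\ge2$ elements, then
\[\log\alpha(B_n,P)=(h-1+o(1))\binom{n}{\lfloor n/2\rfloor}.\]
\end{theorem}

\noindent Jiang, Longbrake, Spiro and Yepremyan \cite{JLSY} proved the induced analogue. For general $P$ there is a basic obstacle: to our knowledge, it was not known that $\La(B_n,P)/\binom{n}{\lfloor n/2\rfloor}$ even converges.

\subsection{Our results}
We first remove this obstacle. Identify $B_n$ with the family of subsets of an $n$-set. The \emph{Lubell mass} of $\cF\sub B_n$ is $\lu(\cF)=\sum_{x\in\cF}\binom{n}{|x|}^{-1}$.

\begin{theorem}\label{thm:limit}
For every finite poset $P$, the limit
\[\pi(P)=\lim_{n\to\infty}\La(B_n,P)\Big/\binom{n}{\lfloor n/2\rfloor}\]
exists. Moreover, for every $\eps>0$ there are $w$ and $L$ such that
\begin{enumerate}
\item[(i)] for all large $n$, some $2w$ consecutive layers of $B_n$ contain a $P$-free family of size at least $(\pi(P)-\eps)\binom{n}{\lfloor n/2\rfloor}$;
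\item[(ii)] every $P$-free $\cF\sub B_n$ whose members have sizes in $[L,n-L]$ has $\lu(\cF)\le\pi(P)+\eps$.
\end{enumerate}
\end{theorem}

The main new ingredient is Lemma \ref{lem:flat}, which moves a family spread over many layers into a bounded number of layers while losing little Lubell mass. It takes many independent random samples of the family and lets an iterated majority vote decide which sample is used at each point. Sharpening a threshold by iteration is an old idea from circuit theory, due to Moore and Shannon \cite{MoSh} and Valiant \cite{Val}.

Our main result is that the same constant governs both the extremal problem and the counting problem, in every $[t]^n$.

\begin{theorem}\label{thm:main}
For every finite poset $P$ and $\eps>0$ there is $n_0$ such that for all $n\ge n_0$ and $t\ge2$,
\[(\pi(P)-\eps)N(t,n)\le\La([t]^n,P)\le\log\alpha([t]^n,P)\le(\pi(P)+\eps)N(t,n).\]
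\end{theorem}

\noindent If $P$ is not an antichain, then each layer is $P$-free, so $\pi(P)\ge1$ and
\[\log\alpha([t]^n,P)=(1+o(1))\La([t]^n,P)\]
uniformly in $t$. The case $t=2$ is the conjecture of \cite{GNPV}. Since Bukh \cite{Bukh} showed that $\pi(P)=h-1$ for the posets of Theorem \ref{thm:BGW}, both his theorem and Theorem \ref{thm:BGW} extend to all $[t]^n$.

As in \cite{Pip,PST}, the counting argument bounds the entropy of a uniformly random family by first exposing a small random part of it. The observation that such an exposure destroys most correlations goes back to \cite{Mon,RT}, and the resulting Lemma \ref{lem:entropy} is a soft relative of the container theorem of Campos and Samotij \cite{CS}.

We do not treat induced copies, and we obtain no explicit rate of convergence. In particular, for antichains we recover Theorem \ref{thm:FRT} only with an unspecified $o(1)$ error.

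\subsection{Connection to a Tur\'an-type problem}
The study of $\La(B_n,P)$ was begun by Katona and Tarj\'an \cite{KT}. Griggs and Lu \cite{GL} conjectured that $\pi(P)$ exists and is an integer; Theorem \ref{thm:limit} proves the first of these assertions. Ellis, Ivan and Leader \cite{EIL} showed that a union of middle layers need not be asymptotically extremal, so there is no general candidate for the value of $\pi(P)$. Our proofs do not need one.

For hypergraphs, Tur\'an densities exist by the averaging argument of Katona, Nemetz and Simonovits \cite{KNS}. That argument applies to families in a bounded number of layers of $B_n$. It fails for families spread over many layers, since such a family may have tiny density in every layer. Theorem \ref{thm:limit} says that spreading gains nothing. It also shows that the Lubell mass, the usual tool for upper bounds (see \cite{GLL}), loses nothing once the extreme layers are discarded.

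\medskip

\noindent\textit{Organization.} Section \ref{sec:basics} contains the tools we need. Theorem \ref{thm:limit} is proved in Section \ref{sec:limit} and Theorem \ref{thm:main} in Section \ref{sec:main}. One computation is deferred to the appendix.

\section{Entropy and Poset Basics}\label{sec:basics}

From now on $P$ is fixed and $k=|P|\ge2$ (for $|P|=1$ there is nothing to prove). We write $N=N(t,n)$, and constants may depend on $k$. A chain with $k$ elements, or \emph{$k$-chain}, contains $P$. A set with no $k$-chain is a union of $k-1$ antichains.

We write $H$ for entropy and $I$ for mutual information, both in bits. We use the chain rule, subadditivity, the bound $H(\bX)\le\log|\mathrm{range}(\bX)|$, and the fact that conditioning does not increase entropy. We also need a consequence of Pinsker's inequality.

\begin{fact}\label{fact:pinsker}
For any events $E,E'$, we have $I(\mathbf 1_E;\mathbf 1_{E'})\ge\bigl(\pr(E\cap E')-\pr(E)\pr(E')\bigr)^2$.
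\end{fact}

Every antichain of $[t]^n$ has size at most $N$ \cite{BTK}, and the layer sizes of $[t]^n$ form a symmetric log-concave sequence \cite{And}. From \cite{FRT} we use the following preliminary estimate, but not Theorem \ref{thm:FRT}.

\begin{theorem}[{\cite[Theorem 2.2]{FRT}}]\label{thm:small}
For $t,n,j\ge2$, the number of antichains of $[t]^n$ of size at most $N/j$ is at most $\exp_2(O(N\log j/j))$, with an absolute implied constant.
\end{theorem}

\begin{lemma}\label{lem:sparse}
If $t,n\ge2$ and $\bX$ is a random subset of $[t]^n$ with no $k$-chain, then
\[H(\bX)\le O\bigl(\sqrt{N\,\E|\bX|}\bigr)+\log(kN).\]
In particular, $H(\bX)\le C_1N$ for some $C_1=C_1(k)\ge1$.
\end{lemma}

\begin{proof}
A set of size $s\ge1$ with no $k$-chain is a union of $3k$ antichains, each of size at most $s'=\min(s,\lfloor N/2\rfloor)$. By Theorem \ref{thm:small} with $j=\lfloor N/s'\rfloor$, there are at most $\exp_2(O(\sqrt{sN}))$ such sets. Now condition on $|\bX|$, which takes at most $kN$ values, and apply Jensen's inequality.
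\end{proof}

The Lubell mass of $\cF\sub B_n$ is the expected number of its members on a uniformly random maximal chain, so $\lu(\cF)<k$ if $\cF$ has no $k$-chain. When $Q$ is an interval isomorphic to a Boolean lattice, $\lu_Q$ denotes Lubell mass computed in $Q$.

For $0\le c\le M-m$, a \emph{random embedding $B_m\to B_M$ with shift $c$} is the map $\phi(x)=\iota(x)\cup C$. Here $\iota$ is a uniformly random injection between the ground sets, and $C$ is a uniformly random $c$-set disjoint from the image of $\iota$.

\begin{fact}\label{fact:embed}
The map $\phi$ is an isomorphism onto its image, and $\phi(x)$ is uniformly distributed on layer $|x|+c$ of $B_M$.
\end{fact}

Finally, we will twice need to discard configurations that occur only a few times.

\begin{lemma}\label{lem:clean}
There is $C_0=C_0(k)$ such that, for every $J\ge1$, every finite poset $X$ has a subset $X'$ with $|X\setminus X'|\le C_0J$ and the following property: each nonempty poset with at most $k$ elements that is contained in $X'$ has $J$ pairwise disjoint copies in $X$.
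\end{lemma}

\begin{proof}
For each isomorphism type with at most $k$ elements that does not have $J$ disjoint copies in $X$, delete all elements of a maximal collection of disjoint copies.
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

We begin by defining $\pi(P)$ through families in boundedly many layers. For even $m\ge2w$, let $B_m(w)$ be the union of layers $m/2-w,\dots,m/2+w-1$ of $B_m$. Let $\cC$ be a class of posets that is closed under isomorphism and under taking subsets, and does not include the $k$-chain. Set
\[\lambda_{w,m}(\cC)=\max\{\lu(\cF):\cF\sub B_m(w),\ \cF\in\cC\}.\]
Pulling a family back by a random embedding $B_m\to B_{m+2}$ with shift $1$ preserves its Lubell mass in expectation, so $\lambda_{w,m}(\cC)$ is nonincreasing in $m$. It is also nondecreasing in $w$. Define
\[\pi_w(\cC)=\lim_{m\to\infty}\lambda_{w,m}(\cC),\qquad\pi(\cC)=\sup_w\pi_w(\cC)\le k.\]

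For the class of $P$-free posets we write $\pi_w(P)$ and $\pi(P)$; we will see that this agrees with the notation of Theorem \ref{thm:limit}. Say that $Y$ is \emph{dominated} by $X$ if every poset with at most $k$ elements that is contained in $Y$ is also contained in $X$. If $X$ has no $k$-chain, we write $\lambda_{w,m}[X]$ and $\pi[X]$ for the quantities associated with the class of posets dominated by $X$. Only finitely many classes arise in this way, and
\begin{equation}\label{eq:dom}
\pi[X]\le\pi(P)\quad\text{whenever $X$ is $P$-free.}
\end{equation}
For subsets $Y,Z$ of a poset, $Y<Z$ means that $y<z$ for all $y\in Y$ and $z\in Z$.

\begin{lemma}\label{lem:super}
If $X$ has no $k$-chain and $X_1<\dots<X_r$ are nonempty subsets of $X$, then $\sum_i\pi[X_i]\le\pi[X]$.
\end{lemma}

\begin{proof}
Fix $w$ and an even $m\ge2rw$, and cut $B_m(rw)$ into $r$ blocks of $2w$ consecutive layers. Take a family attaining $\lambda_{w,2m}[X_i]$ and pull it back by a random embedding $B_m\to B_{2m}$ whose shift sends the $i$th block into $B_{2m}(w)$. This gives a family $\cF_i$ in the $i$th block that is dominated by $X_i$ and, for some outcome, has mass at least $\lambda_{w,2m}[X_i]$.

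Suppose $\bigcup_i\cF_i$ contains a poset with at most $k$ elements. The part of this poset placed in $\cF_i$ is contained in $X_i$, and each relation between different parts goes from a smaller index to a larger one. So $X$ contains the whole poset. Thus $\lambda_{rw,m}[X]\ge\sum_i\lambda_{w,2m}[X_i]$. Now let $m\to\infty$ and then $w\to\infty$.
\end{proof}

We come to the key lemma. A family $\cB$ is \emph{convex} if $x\sub y\sub z$ and $x,z\in\cB$ imply $y\in\cB$. Two sets are \emph{mutually incomparable} if they are disjoint and no element of one is comparable with an element of the other.

\begin{lemma}\label{lem:flat}
Let $w\ge2$, let $m\ge2w$ be even, and let $M\ge2m$. Suppose $\cF\sub\cB\sub B_M$, where $\cB$ is convex and its members have sizes in $[m,M-m]$. Then there is $\cG\sub B_m(w)$ with
\[\lu(\cG)\ge\Bigl(1-\frac{20(\lu(\cB)+1)}{\sqrt w}\Bigr)\lu(\cF)\]
that is a union of mutually incomparable parts, each isomorphic to a subposet of $\cF$.
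\end{lemma}

The idea is as follows. In a random subcube of $B_M$ at a random height, the probability of lying above $\cB$ increases slowly from layer to layer, and the density of $\cF$ is exactly $\lu(\cF)$ times this rate of increase. Taking the median of three independent samples multiplies the rate and the density by almost the same factor. We repeat this until nearly all of the increase takes place within $2w$ layers.

\begin{proof}
Put $\Lambda=\lu(\cB)$. Choose an integer $D$ so large that $R:=\lceil(3/2)^Dw^{3/4}\rceil\ge2M+2$, and set $\beta=(3/2)^D/R$. Then
\begin{equation}\label{eq:beta}
w^{-3/4}/2\le\beta\le w^{-3/4}.
\end{equation}
A \emph{pattern} is an order-preserving labelling of $B_m$ by the chain $\{0<*<1\}$, together with a set of \emph{selected} points, all labelled $*$. We construct random patterns of orders $0,1,\dots,D$.

\smallskip
\noindent$\bullet$ \textit{Order $0$.} Define $\chi$ on $B_M$ as follows. Put $\chi(y)=*$ if $y\in\cB$. If $y\notin\cB$, put $\chi(y)=1$ when $y$ is a superset of a member of $\cB$ or $|y|>M-m$, and $\chi(y)=0$ otherwise. Since $\cB$ is convex, $\chi$ is order-preserving. Let $u_j$ be the fraction of layer $j$ on which $\chi=1$. Then $u_j=0$ for $j<m$ and $u_j=1$ for $j>M-m$, and we use these values for all integers $j$ in these ranges.

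Let $W$ be an interval of $R$ integers containing $[0,M-m]$, and choose $c\in W$ uniformly. If $c<0$, label every point of $B_m$ by $0$, and if $c>M-m$, label every point by $1$. Otherwise take a random embedding $\phi:B_m\to B_M$ with shift $c$, label $x$ by $\chi(\phi(x))$, and select $x$ if $\phi(x)\in\cF$.

For a point in layer $i$ of $B_m$, let $a_i$, $b_i$ and $f_i$ be the probabilities that it is labelled $1$, labelled $*$, and selected. By Fact \ref{fact:embed}, $a_i=R^{-1}\sum_{c\in W}u_{i+c}$, and
\begin{equation}\label{eq:order0}
a_{i+1}-a_i=\frac1R\quad(0\le i<m),\qquad b_i=\frac{\Lambda}{R},\qquad f_i=\frac{\lu(\cF)}{R}.
\end{equation}
Moving $W$ by one step changes $a_{m/2}$ by at most $1/R$. In the leftmost position of $W$ we have $a_{m/2}\le(M+1)/R\le1/2$, and in the rightmost position $a_{m/2}\ge1/2$. So we may fix $W$ with
\begin{equation}\label{eq:centre}
|a_{m/2}-1/2|\le1/R.
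\end{equation}

\smallskip
\noindent$\bullet$ \textit{From order $l$ to order $l+1$.} Take three independent patterns of order $l$. Label each point by the median of its three labels; this is order-preserving. Select $x$ if its three labels are $0,*,1$ in some order and $x$ is selected in the pattern that labels it $*$.

Suppose $x\sub y$ are both selected. The triple of labels of $x$ is coordinatewise at most that of $y$, and both are permutations of $(0,*,1)$, so the triples are equal. Hence the selected set splits into three mutually incomparable sets, each contained in the selected set of one of the three patterns. By induction, the selected set at every order is a union of mutually incomparable parts isomorphic to subposets of $\cF$. It remains to show that, at order $D$, its intersection with $B_m(w)$ has large expected mass.

\smallskip
\noindent$\bullet$ \textit{The expected mass.} Let $a_i^l,b_i^l,f_i^l$ be the three probabilities at order $l$ (superscripts are indices), and put $z_i^l=1-a_i^l-b_i^l$. With $\psi(a)=3a^2-2a^3$,
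\[a_i^{l+1}=\psi(a_i^l),\qquad b_i^{l+1}=\psi(a_i^l+b_i^l)-\psi(a_i^l),\qquad f_i^{l+1}=6a_i^lz_i^lf_i^l.\]
On $[0,1]$ we have $0\le\psi'(a)=6a(1-a)\le3/2$ and $|\psi''|\le6$. So \eqref{eq:order0} gives
\[b_i^l\le(3/2)^l\Lambda/R,\qquad0\le a_{i+1}^l-a_i^l\le(3/2)^l/R.\]
By the mean value theorem, $a_{i+1}^D-a_i^D=R^{-1}\prod_{l<D}\psi'(\xi_l)$ for some $\xi_l\in[a_i^l,a_{i+1}^l]$, and
\[\psi'(\xi_l)\le6a_i^l(1-a_i^l)+6(3/2)^l/R\le6a_i^lz_i^l+6(\Lambda+1)(3/2)^l/R.\]
Both $\psi'(\xi_l)$ and $6a_i^lz_i^l$ lie in $[0,3/2]$. Replacing the factors one at a time, and using $\sum_{l<D}(3/2)^l\le2(3/2)^D$, we get
\[a_{i+1}^D-a_i^D\le\frac1R\prod_{l<D}6a_i^lz_i^l+8(\Lambda+1)\beta^2.\]
Multiplying by $\lu(\cF)$ and summing over the layers of $B_m(w)$ gives
\begin{equation}\label{eq:mass}
\sum_{i=m/2-w}^{m/2+w-1}f_i^D\ge\bigl(a_{m/2+w}^D-a_{m/2-w}^D-16(\Lambda+1)w\beta^2\bigr)\lu(\cF).
\end{equation}

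Let $v_0=2(w-1)/R\in(0,1)$ and $v_{l+1}=(3v_l-v_l^3)/2$, so that $\psi((1\pm v_l)/2)=(1\pm v_{l+1})/2$. By \eqref{eq:order0} and \eqref{eq:centre}, $a_{m/2+w}^D-a_{m/2-w}^D\ge v_D$. With $s=v_l^2$,
\[\frac{v_{l+1}^2}{1-v_{l+1}^2}=\frac{(3-s)^2}{(1-s)(4-s)}\cdot\frac{v_l^2}{1-v_l^2}\ge\frac94\cdot\frac{v_l^2}{1-v_l^2}.\]
Therefore
\[1-v_D\le\frac{1-v_D^2}{v_D^2}\le\frac{(4/9)^D}{v_0^2}=\frac1{4\beta^2(w-1)^2}\stackrel{\eqref{eq:beta}}{\le}\frac4{\sqrt w}.\]
Since also $w\beta^2\le1/\sqrt w$, the right side of \eqref{eq:mass} is at least $(1-20(\Lambda+1)/\sqrt w)\lu(\cF)$. The left side is the expected mass of the selected points in $B_m(w)$, so some outcome gives the required $\cG$.
\end{proof}

A general family need not lie in a convex set of bounded mass. We handle this by cutting $B_n$ into intervals of a well-chosen dimension.

\begin{theorem}\label{thm:lubell}
For every $\eps>0$ there is $L=L(k,\eps)$ such that the following holds for all $n$. If $\cF\sub B_n$ has no $k$-chain and its members have sizes in $[L,n-L]$, then $\lu(\cF)\le\pi[\cF]+\eps$.
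\end{theorem}

\begin{proof}
Put $\gamma=\eps/(3k)$. Given an integer $\ell\ge1$, choose in turn
\begin{itemize}
\item $w\ge2$ with $20(2\ell+1)k/\sqrt w\le\gamma$;
\item an even $m\ge\max(2w,\ell)$ with $\lambda_{w,m}[X]\le\pi[X]+\gamma$ for every $X$ with no $k$-chain (possible since there are finitely many classes);
\item $M=M(\ell)\ge2m$ with $2mk/M\le\gamma$ and $C_0k/M\le\gamma$.
\end{itemize}
Let $\ell_0=1$, $\ell_{j+1}=M(\ell_j)$, and $L=\ell_{\lceil k^2/\gamma\rceil}$.

For $x\in B_n$, let $\hgt(x)<k$ be the largest size of a chain in $\cF$ consisting of subsets of $x$. Let $x^{-\ell}$ be obtained from $x$ by deleting $\ell$ uniformly random elements. For $\ell\le L$ put
\[\theta(\ell)=\sum_{x\in\cF}\binom{n}{|x|}^{-1}\E\,\hgt(x^{-\ell}).\]
This is nonincreasing in $\ell$ and lies in $[0,k^2]$. So there is $j<\lceil k^2/\gamma\rceil$ such that $\ell=\ell_j$ and $M=\ell_{j+1}$ satisfy
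\begin{equation}\label{eq:scale}
\theta(\ell)-\theta(M)\le\gamma.
\end{equation}
Fix this $\ell$ and the associated $w,m,M$.

Take a uniformly random maximal chain $x_0\subset\dots\subset x_n$ of $B_n$ and an independent uniform residue modulo $M$. The \emph{windows} are the intervals $[x_j,x_{j+M}]$ with $0\le j\le n-M$ and $j$ in that residue class. Consider a window $Q\cong B_M$ with bottom element $A$, and let $U=\{x\in Q:\hgt(x)>\hgt(A)\}$, an up-set of $Q$. For $x\in Q$ with $|x\setminus A|\ge\ell$, let $x'$ be obtained by deleting $\ell$ random elements of $x\setminus A$, and let $\rho(x)=\pr(x'\in U\mid Q)$. Define
\[\cB_Q=\{x\in U:m\le|x\setminus A|\le M-m,\ \rho(x)\le1/2\},\qquad\cF_Q=\cF\cap\cB_Q.\]
The theorem follows from two assertions:
\begin{equation}\label{eq:win1}
\E\sum_Q\lu_Q(\cF_Q)\ge\lu(\cF)-3\gamma,
\end{equation}
and, for every window $Q$,
\begin{equation}\label{eq:win2}
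\lu_Q(\cF_Q)\le\pi[\cF_Q]+3\gamma.
\end{equation}
Indeed, the nonempty families $\cF_Q$ are totally ordered by $<$, so there are at most $k-1$ of them. By \eqref{eq:win2} and Lemma \ref{lem:super}, the sum in \eqref{eq:win1} is always at most $\pi[\cF]+3(k-1)\gamma$.

\smallskip
\noindent$\bullet$ \textit{Proof of \eqref{eq:win1}.} Fix $x\in\cF$ and $0\le i<M$, and let $E_{x,i}$ be the event that $x$ lies in layer $i$ of some window $Q$. Since $M\le|x|\le n-M$, symmetry gives
\[\binom Mi^{-1}\pr(E_{x,i})=\frac1M\binom{n}{|x|}^{-1}.\]
Summing over all $x$ and $i$ gives $\lu(\cF)$, and the values $i\notin[m,M-m]$ contribute at most $2mk/M\le\gamma$.

Now let $i\in[m,M-m]$ and condition on $E_{x,i}$. Then $x\in U$, because $x\in\cF$ and $x\supsetneq A$. Also $A$ is distributed as $x^{-i}$, the set $x'\supseteq A$ is distributed as $x^{-\ell}$, and $i\le M$. By Markov's inequality,
\[\pr(x\notin\cB_Q\mid E_{x,i})\le2\,\E[\hgt(x')-\hgt(A)\mid E_{x,i}]\le2\bigl(\E\,\hgt(x^{-\ell})-\E\,\hgt(x^{-M})\bigr).\]
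By \eqref{eq:scale}, the total mass lost in this way is at most $2\gamma$.

\smallskip
\noindent$\bullet$ \textit{Proof of \eqref{eq:win2}.} We can generate $x'$ for all $x\in Q$ at once, by ordering the ground set randomly and deleting the last $\ell$ elements of $x\setminus A$. Then $x\sub y$ implies $x'\sub y'$. So $\rho$ is increasing and $\cB_Q$ is convex.

Let $u_i$ be the density of $U$ in layer $i$ of $Q$. For uniform $x$ in layer $i\ge\ell$, we have $\pr(x\in U,\,x'\notin U)=u_i-u_{i-\ell}$. Hence
\[\lu_Q(\cB_Q)\le2\sum_{i=\ell}^M(u_i-u_{i-\ell})\le2\ell.\]

Apply Lemma \ref{lem:clean} to $\cF_Q$ with $J=k$, obtaining $\cF_Q'$. Each deleted element has mass at most $1/M$, so we lose at most $\gamma$. Lemma \ref{lem:flat}, applied to $\cF_Q'\sub\cB_Q$, then gives $\cG\sub B_m(w)$ with $\lu(\cG)\ge\lu_Q(\cF_Q)-2\gamma$.

We claim that $\cG$ is dominated by $\cF_Q$. A poset with at most $k$ elements that is contained in $\cG$ splits into pieces, with no relations between them, each of which is contained in $\cF_Q'$. Each piece has $k$ disjoint copies in $\cF_Q$, so we can greedily choose disjoint copies of all the pieces. This proves the claim, and so $\lu(\cG)\le\lambda_{w,m}[\cF_Q]\le\pi[\cF_Q]+\gamma$.
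\end{proof}

The matching lower bound is just as easy to prove for all $t$.

\begin{lemma}\label{lem:lower}
Fix $w$. As $n\to\infty$, uniformly in $t\ge2$, some $2w$ consecutive layers of $[t]^n$ contain a $P$-free set of size at least $(\pi_w(P)-o(1))N$.
\end{lemma}

\begin{proof}
Let $r=(t-1)n$ and $j_0=\lfloor r/2\rfloor$, and let $N_j$ be the size of layer $j$ of $[t]^n$. The map $x\mapsto\{(a,i):1\le a\le n,\ 1\le i\le x_a\}$ embeds $[t]^n$ in $B_r$ and preserves rank. Compose it with a random embedding $B_r\to B_{2r}$ with shift $r-j_0$, and pull back a $P$-free family in $B_{2r}(w)$ of mass at least $\pi_w(P)$. The result is $P$-free and lies in layers $j_0-w,\dots,j_0+w-1$. Its expected size is at least $\pi_w(P)N_{j_0-w}$.

Write $N_{j_0-w}=(1-\eta)N$. Log-concavity gives $N_{j_0-iw}\le(1-\eta)^iN$ for $i\ge1$. By unimodality and symmetry, $\eta t^n\le2wN$, so $\eta=o(1)$ by \eqref{eq:width}.
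\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
With $\pi(P)$ as defined in this section, (i) follows from Lemma \ref{lem:lower}, and (ii) follows from Theorem \ref{thm:lubell} and \eqref{eq:dom}. Any $\cF\sub B_n$ has $|\cF|\le\lu(\cF)\binom{n}{\lfloor n/2\rfloor}$, and only $O(n^L)$ sets have size outside $[L,n-L]$. So (i) and (ii) together show that $\La(B_n,P)/\binom{n}{\lfloor n/2\rfloor}\to\pi(P)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We will transfer Theorem \ref{thm:lubell} to $[t]^n$ using a random string of Boolean intervals that covers almost all points sufficiently well. It plays the role of the random chain in \cite{FRT}.

A \emph{string} is a sequence of intervals $Q_j=[A_j,A_{j+1}]$ in $[t]^n$ with $A_{j+1}-A_j\in\{0,1\}^n$, so each $Q_j$ is a Boolean lattice. A point of $Q_j$ is \emph{$L$-deep} if its rank differs by at least $L$ from those of both $A_j$ and $A_{j+1}$. The following proposition is proved in the appendix.

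\begin{proposition}\label{prop:string}
Fix $\gamma>0$ and integers $K,L\ge1$. For all large $n$ and all $t\ge2$, there are a set $V^*\sub[t]^n$ and a random string $(Q_j)$ such that
\begin{enumerate}
\item[(a)] $[t]^n\setminus V^*$ is covered by at most $\gamma N$ chains;
\item[(b)] for every $x\in V^*$ and every $T\sub[t]^n\setminus\{x\}$ with $|T|\le K$,
\[\E\sum_j\lu_{Q_j}(\{x\})\ge\frac{1-\gamma}{N},\]
where the sum is over those $j$ for which $x$ is $L$-deep in $Q_j$ and $T\cap Q_j=\emptyset$.
\end{enumerate}
\end{proposition}

Say that $G\sub[t]^n$ is \emph{$K$-almost $P$-free} if each $x\in G$ can be assigned a set $T(x)\sub[t]^n\setminus\{x\}$ of size at most $K$ so that every copy of $P$ in $G$ includes two points $x,y$ with $y\in T(x)$. We call such a pair \emph{marked}.

The first inequality in Theorem \ref{thm:main} follows from Lemma \ref{lem:lower}, and the second is \eqref{eq:triv}. The third follows from the next two lemmas.

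\begin{lemma}\label{lem:entropy}
For every $\eps>0$ there is $K$ such that, for all large $n$ and all $t\ge2$, some $K$-almost $P$-free $G\sub[t]^n$ satisfies $\log\alpha([t]^n,P)\le|G|+\eps N$.
\end{lemma}

\begin{lemma}\label{lem:robust}
Fix $K$ and $\eps>0$. For all large $n$ and all $t\ge2$, every $K$-almost $P$-free $G\sub[t]^n$ has $|G|\le(\pi(P)+\eps)N$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
Let $\bF$ be a uniformly random $P$-free subset of $[t]^n$, so that $H(\bF)=\log\alpha([t]^n,P)$, and let $\eta_x$ be the indicator of $x\in\bF$. Fix a small $p>0$, to be chosen in terms of $\eps$ and $k$, and set
\[\delta=2^{-C_1/p^2},\qquad\kappa=(\delta/2)^{2k+2},\qquad J=\lceil2C_1/(p^2\kappa)\rceil,\qquad K_0=\lceil(J/p)^k\rceil,\qquad K=kK_0.\]

\smallskip
\noindent$\bullet$ \textit{Exposing a random sample.} Let $\bS_0,\dots,\bS_J$ be random subsets of $[t]^n$, independent of each other and of $\bF$. The set $\bS_0$ includes each point independently with probability $p$, and each of the others does so with probability $p/J$. Put
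\[\Theta_i=(\bS_j,\bF\cap\bS_j)_{j\le i},\qquad\Psi_i=\sum_xH(\eta_x\mid\Theta_i).\]
For any fixed set $S$, the chain rule gives
\[H(\bF)\ge H(\bF\cap S)\ge\sum_{x\in S}H\bigl(\eta_x\mid\bF\cap(S\setminus\{x\})\bigr).\]
Average this over $S=\bS_0$. The event $x\in\bS_0$ is independent of $\bS_0\setminus\{x\}$, so we obtain $H(\bF)\ge p\Psi_0$. By Lemma \ref{lem:sparse}, $\Psi_0\le C_1N/p$. The sequence $\Psi_i$ is nonnegative and nonincreasing, so we can fix $i<J$ such that, with $\Theta=\Theta_i$ and $\bS=\bS_{i+1}$,
\begin{equation}\label{eq:stable}
\sum_xI(\eta_x;\,\bS,\bF\cap\bS\mid\Theta)=\Psi_i-\Psi_{i+1}\le\frac{C_1N}{pJ}\le\frac{p\kappa N}2.
\end{equation}

\smallskip
\noindent$\bullet$ \textit{Defining the set.} Write $\pr_\Theta$ for probability conditioned on $\Theta$, and let $q_x=\pr_\Theta(x\in\bF)$. Call $x$ \emph{likely} if $q_x\ge\delta$. A nonempty set $Y\not\ni x$ with $|Y|<k$ is a \emph{witness} for a likely point $x$ if
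\[\pr_\Theta(Y\sub\bF)\ge(\delta/2)^k\quad\text{and}\quad\pr_\Theta(x\in\bF\mid Y\sub\bF)\le\delta/2.\]
A likely point is \emph{fragile} if it has $K_0$ pairwise disjoint witnesses. Let $\bG$ be the set of likely points that are not fragile; it is determined by $\Theta$. For $x\in\bG$, let $T(x)$ be the union of a maximal collection of disjoint witnesses for $x$. Then $|T(x)|\le K$, and $T(x)$ meets every witness for $x$.

We check that $\bG$ is $K$-almost $P$-free. Let $\{x_1,\dots,x_k\}$ be a copy of $P$ in $\bG$. It is never a subset of $\bF$, so there is a least $j$ with $\pr_\Theta(x_1,\dots,x_j\in\bF)<(\delta/2)^j$. Since $x_1$ is likely, $j\ge2$. Then $\{x_1,\dots,x_{j-1}\}$ is a witness for $x_j$, and so it meets $T(x_j)$.

\smallskip
\noindent$\bullet$ \textit{Bounding $\E|\bF\setminus\bG|$.} If $x$ is not likely, then the entropy of $\eta_x$ under $\pr_\Theta$ is at least $q_x\log(1/\delta)$. So the expected number of points of $\bF$ that are not likely is at most $\Psi_i/\log(1/\delta)\le pN$.

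If $Y$ is a witness for $x$, then under $\pr_\Theta$ the events $x\in\bF$ and $Y\sub\bF$ have covariance at most $-(\delta/2)^{k+1}$. By Fact \ref{fact:pinsker}, their indicators have mutual information at least $\kappa$. If $x$ is fragile, then $\bS$, which is independent of $(\bF,\Theta)$, includes some witness for $x$ with probability at least $1-(1-(p/J)^k)^{K_0}\ge1/2$. The term for $x$ in \eqref{eq:stable} is therefore at least $(\kappa/2)\pr(x\text{ is fragile})$, and the expected number of fragile points is at most $pN$. Altogether, $\E|\bF\setminus\bG|\le2pN$.

\smallskip
\noindent$\bullet$ \textit{Bounding $H(\bF)$.} Let $\bR=\bS_0\cup\dots\cup\bS_i$. Since $|\bF|\le kN$, we have $\E|\bF\cap\bR|\le2pkN$. The sets $\bS_j$ are independent of $\bF$, and given these sets, $\bF\cap\bR$ determines $\Theta$. Thus
\begin{align*}
H(\bF)&\le H(\bF\cap\bR)+H(\bF\cap\bG\mid\Theta)+H(\bF\setminus\bG)\\
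&\le\E|\bG|+O(\sqrt p\,N)+2\log(kN),
\end{align*}
by Lemma \ref{lem:sparse}. For small $p$ and large $n$ this is at most $\E|\bG|+\eps N$. Take $G$ to be a largest possible value of $\bG$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:robust}]
Put $h=(2K+1)k$ and $J=kK+1$. The marked pairs within any $h$ points of $G$ form a graph of average degree at most $2K$. By Tur\'an's theorem, some $k$ of these points include no marked pair. As a $k$-chain is a copy of $P$, it follows that $G$ has no $h$-chain.

Fix a small $\gamma>0$, and choose $L\ge\max\{L(k,\gamma),C_0J/\gamma\}$, where $L(k,\gamma)$ is from Theorem \ref{thm:lubell}. Take $V^*$ and $(Q_j)$ from Proposition \ref{prop:string}. Let $G_j$ be the set of $x\in G$ that are $L$-deep in $Q_j$ and have $T(x)\cap Q_j=\emptyset$. The proposition gives
\begin{equation}\label{eq:cover}
|G\setminus V^*|\le h\gamma N\quad\text{and}\quad\E\sum_j\lu_{Q_j}(G_j)\ge(1-\gamma)\frac{|G\cap V^*|}{N}.
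\end{equation}

Fix an outcome of the string. The nonempty $G_j$ are totally ordered by $<$, so there are fewer than $h$ of them. Apply Lemma \ref{lem:clean} to each, with the above $J$, to obtain $G_j'\sub G_j$. An $L$-deep point has mass at most $1/L$, so $\lu_{Q_j}(G_j')\ge\lu_{Q_j}(G_j)-\gamma$.

We claim that $G'=\bigcup_jG_j'$ is $P$-free. Suppose it contains $P$, and let $P_j$ be the part of $P$ placed in $G_j'$. Each nonempty $P_j$ has $J$ disjoint copies in $G_j$; choose one of them uniformly, independently for different $j$. Every relation of $P$ between different parts goes from a smaller index to a larger one, so the chosen points form a copy of $P$ in $G$. No marked pair lies within a single $G_j$. Given the choice in $G_j$, any particular point outside $G_j$ is chosen with probability at most $1/J$. So the expected number of marked pairs in the copy is at most $kK/J<1$. Some copy of $P$ in $G$ therefore has no marked pair, a contradiction.

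Now Theorem \ref{thm:lubell}, Lemma \ref{lem:super} and \eqref{eq:dom} give
\[\sum_j\lu_{Q_j}(G_j)\le\sum_j\pi[G_j']+2h\gamma\le\pi[G']+2h\gamma\le\pi(P)+2h\gamma.\]
Together with \eqref{eq:cover}, this shows that
\[\frac{|G|}N\le\frac{\pi(P)+2h\gamma}{1-\gamma}+h\gamma,\]
which is at most $\pi(P)+\eps$ for small $\gamma$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:string}}

Throughout, asymptotic notation refers to $n\to\infty$ and is uniform in $t$ and in the points and times considered. For an integer $j$, put
\[g(j)=2j-t+1,\qquad c(j)=(j+1)(t-1-j)/t.\]
Then $c(-1)=c(t-1)=0$, $c(j)\le t/4$, and
\begin{equation}\label{eq:cg}
c(j-1)-c(j)=\frac{g(j)}t,\qquad t\,c(j)=\frac{t^2-(g(j)+1)^2}4,\qquad t\,c(j-1)=\frac{t^2-(g(j)-1)^2}4.
\end{equation}

\smallskip
\noindent$\bullet$ \textit{The set $V^*$.} For uniform $j\in[t]$, the means of $g(j)$ and $g(j)^2$ are $0$ and $(t^2-1)/3$. With $\sigma$ as in \eqref{eq:width}, let $V^*$ consist of the points $x$ with
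\[\Bigl|\sum_ag(x_a)\Bigr|\le tn^{2/3}\quad\text{and}\quad\Bigl|\sum_ag(x_a)^2-4\sigma^2\Bigr|\le t^2n^{2/3}.\]
If $x\notin V^*$, then one of the corresponding sums over $a\ge2$ differs from its mean by at least $t(n^{2/3}-1)$ or $t^2(n^{2/3}-1)$, respectively. By Hoeffding's inequality, the complement of $V^*$ is covered by $t^{n-1}e^{-\Omega(n^{1/3})}$ lines in the first coordinate direction. This is $o(N)$ by \eqref{eq:width}, which proves (a). Note also that, by \eqref{eq:cg}, for $x\in V^*$,
\begin{equation}\label{eq:rates}
\sum_at\,c(x_a)=(2+o(1))\sigma^2\quad\text{and}\quad\sum_at\,c(x_a-1)=(2+o(1))\sigma^2.
\end{equation}

\smallskip
\noindent$\bullet$ \textit{The string.} Fix a small $\eta>0$ and then a constant $D$ that is large in terms of $\eta$ and $L$. Put $\tau=D/(2\sigma^2)$, and let $s_0$ be a multiple of $\tau$ in $[n^{-0.4}/t,\,2n^{-0.4}/t]$. For $|s|\le s_0$, define a probability measure on $[t]$ by
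\[\nu_s(j)=\frac{1+s\,g(j)}t=\frac{1+o(1)}t.\]
Choose $\bA_{-s_0}$ with law $\nu_{-s_0}^{\otimes n}$. For $s=-s_0,-s_0+\tau,\dots,s_0-\tau$, obtain $\bA_{s+\tau}$ from $\bA_s$ by independently increasing each coordinate by one, with probability $\tau c(j)/\nu_s(j)=O(D/n)$ if its value is $j$. By \eqref{eq:cg}, $\bA_s$ has law $\nu_s^{\otimes n}$ for every such $s$. Our string consists of the intervals $Q_s=[\bA_s,\bA_{s+\tau}]$. A \emph{direction} of $Q_s$ is a coordinate in which its two ends differ.

\smallskip
\noindent$\bullet$ \textit{One interval.} Fix $x\in V^*$, a set $T$ as in (b), and $s$. For $u\in[0,1]$, let $\bX_u$ be obtained from $\bA_s$ by increasing each direction of $Q_s$ independently with probability $u$. By \eqref{eq:cg}, $\bX_u$ has law $\nu_r^{\otimes n}$, where $r=s+u\tau$.

Condition on $\bX_u=x$. The coordinates remain independent. Coordinate $a$ of $\bA_s$ is less than $x_a$ with probability $u\tau c(x_a-1)/\nu_r(x_a)$, and coordinate $a$ of $\bA_{s+\tau}$ exceeds $x_a$ with probability $(1-u)\tau c(x_a)/\nu_r(x_a)$. By \eqref{eq:rates}, the rank distances from $x$ to the bottom and top of $Q_s$ are sums of independent indicators, with means $(1+o(1))uD$ and $(1+o(1))(1-u)D$. Moreover, each $y\in T$ differs from $x$ in some coordinate, which must be a direction of $Q_s$ if $y\in Q_s$. This has conditional probability $O(D/n)$.

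Let $E_s$ be the event that $x$ is $L$-deep in $Q_s$, that $T\cap Q_s=\emptyset$, and that $Q_s$ has dimension at least $(1-\eta)D$. By Chebyshev's inequality and the choice of $D$, for large $n$,
\[\pr(E_s\mid\bX_u=x)\ge1-\eta\qquad\text{for all }u\in[\eta,1-\eta].\]
If $Q_s$ has dimension $d$ and $x$ lies in its $i$th layer, then
\[\lu_{Q_s}(\{x\})=\binom di^{-1}=(d+1)\int_0^1u^i(1-u)^{d-i}\,du=(d+1)\int_0^1\pr(\bX_u=x\mid Q_s)\,du.\]
It follows that
\begin{equation}\label{eq:one}
\E\bigl[\mathbf 1_{E_s}\lu_{Q_s}(\{x\})\bigr]\ge(1-\eta)^2D\int_\eta^{1-\eta}\nu_{s+u\tau}^{\otimes n}(x)\,du.
\end{equation}

\smallskip
\noindent$\bullet$ \textit{Summing over the string.} Let $W=\bigcup_s[s+\eta\tau,\,s+(1-\eta)\tau]$, a set symmetric about $0$. Since $|rg(j)|\le2n^{-0.4}$ for $r\in W$ and $j\in[t]$,
\[\nu_r^{\otimes n}(x)=t^{-n}\exp\Bigl(r\sum_ag(x_a)-\frac{r^2}2\sum_ag(x_a)^2+o(1)\Bigr).\]
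Pair $r$ with $-r$ and use $\cosh\ge1$ to discard the linear term. We have $\sum_ag(x_a)^2=(4+o(1))\sigma^2$, while $\tau\sigma\to0$ and $s_0\sigma\to\infty$. Hence
\[\int_W\nu_r^{\otimes n}(x)\,dr\ge(1-2\eta-o(1))\,t^{-n}\frac{\sqrt{2\pi}}{2\sigma}.\]
Summing \eqref{eq:one} over $s$, and recalling that $D/\tau=2\sigma^2$, we see that the expectation in (b) is at least
\[(1-\eta)^2(1-2\eta-o(1))\frac{\sqrt{2\pi}\,\sigma}{t^n}\stackrel{\eqref{eq:width}}{\ge}\frac{1-5\eta}N\]
for large $n$. Taking $\eta\le\gamma/5$ proves (b). \qed

\end{document}
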